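\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}

\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\eps{\varepsilon}
\DeclareMathOperator{\size}{size}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{Four-point circles and bicircular quartics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A circle is \emph{$4$-rich} for a planar point set if it contains at least four points of the set.
We show that $n$ points, with at most $m$ on a circle or a line and at most $M$ on an irreducible curve of circular degree $2$, span $O(n^{3-c}+nM^2+n^2m)$ such circles, where $c>0$ is an absolute constant.
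The last two terms are best possible.
Thus the curves that solve the orchard problem for circles also account for every configuration that comes within a small power of $n$ of the maximum.
The proof works over the complex numbers, where it also gives a structure theorem for sets with few ordinary circles.
\end{abstract}

\section{Introduction}\label{sec:intro}

A circle is \emph{ordinary} for a finite planar set if it passes through exactly three of its points, and \emph{$4$-rich} if it passes through at least four. Lines count as circles.
After Green and Tao~\cite{GT} settled the Dirac--Motzkin conjecture and the orchard problem for large sets, both questions were answered for circles in~\cite{LMMSSZ}.
A set of $n$ points spans at most $n^3/24$ $4$-rich circles, and the extremal sets lie on curves of circular degree $2$, that is, on bicircular quartics and their inverses.
Lin and Swanepoel proved corresponding results for planes~\cite{LS19} and for hyperspheres~\cite{LS}.

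These papers describe the sets in which almost no circle is ordinary. They all depend on Euler's formula, so they say nothing about complex points, and nothing about a set in which only one triple in a hundred has a fourth point on its circle.
One would like to know whether algebraic curves are responsible for \emph{every} configuration with many $4$-rich circles.
Elekes and Szab\'o~\cite{ES} raised this type of question for lines.
For circles, the closest result is due to Raz, Sharir, and de Zeeuw~\cite{RSZ}. They assume that the points already lie on a curve of bounded degree, and obtain the bound $O(n^{8/3})$ unless the curve contains one of a few types of curve of low degree.

In this paper we answer the question for arbitrary point sets, with a power saving.

\begin{definition}
Give the point $(u,v)\in\CC^2$ the coordinates $x=u+iv$ and $y=u-iv$, and so regard $\CC^2$ as part of $\cQ=\CC\PP^1\times\CC\PP^1$.
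A \emph{circle} is an irreducible curve of bidegree $(1,1)$ in $\cQ$, and a \emph{bicircular quartic} is any curve of bidegree $(2,2)$.
A subset of $\cQ$ is in \emph{general position} if no two of its points have the same $x$-coordinate or the same $y$-coordinate.
\end{definition}

Every subset of $\RR^2$ is in general position, and the circles it spans are the usual circles and lines.
The real curves of bidegree $(2,2)$ are those of spherical degree $2$ in the language of~\cite{LS}. The irreducible ones are the classical bicircular quartics, the circular cubics, and the conics other than circles.

Theorem~\ref{thm:bound} is our main result. Throughout, $c$ denotes a positive absolute constant.

\begin{theorem}\label{thm:bound}
Let $P$ be a set of $n$ points in $\RR^2$, or of $n$ points in general position in $\CC^2$.
Suppose that no circle contains more than $m$ points of $P$, and no irreducible bicircular quartic contains more than $M$.
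Then $P$ spans
\[ O\left(n^{3-c}+nM^2+n^2m\right) \]
$4$-rich circles. The same bound holds for the number of triples of $P$ whose circle is not ordinary.
\end{theorem}

The second term is attained by $n/M$ generic copies of a subgroup of order $M$ of an ellipse, and the third by $n/m$ aligned concentric regular $m$-gons with generic radii.
In particular, if $P$ spans $\delta n^3$ $4$-rich circles, where $\delta$ is at least a large multiple of $n^{-c}$, then $\Omega(\delta n)$ of its points lie on a circle or $\Omega(\sqrt\delta\, n)$ lie on an irreducible bicircular quartic.
The corresponding statement for lines is false: a square grid of $n$ points has $\Omega(n^2)$ lines with three or more points, but only $O(\sqrt n)$ points on any cubic.

At the other end of the range we obtain a theorem of Green--Tao type over $\CC$.

\begin{theorem}\label{thm:ordinary}
If $n$ points in general position in $\CC^2$ span at most $\delta n^3$ ordinary circles, then all but $O(\delta n+n^{1-c})$ of them lie on a bicircular quartic.
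\end{theorem}

Since the conics through two fixed points behave like complex circles, we also get an inverse theorem for conics.

\begin{theorem}\label{thm:conics}
Let $P$ be a set of $n$ points in $\CC\PP^2$, with no three on a line and at most $M$ on any cubic. Then $O(n^{5-c}+n^3M^2)$ conics contain six or more points of $P$.
\end{theorem}

The value of $c$ given by our proof is very small, and we have not computed it.
The proof uses the factorisation of the squared distance as $(x-x')(y-y')$, which has no counterpart in higher dimensions. So we leave the following open. For odd $d$ it bears on~\cite[Problem~1.3]{LS}.

\begin{prob}
Is there an analogue of Theorem~\ref{thm:bound} for $(d+2)$-point hyperspheres in $\RR^d$ when $d\ge3$?
\end{prob}

All three theorems come from the structure theorem below.
Call a curve \emph{rich} if it is irreducible, has bidegree at most $(2,2)$, and contains at least $n^{0.9}$ points of $P$.
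Call four points of $P$ \emph{special} if they lie on one rich curve or on the union of two rich circles.

\begin{theorem}\label{thm:structure}
There is an absolute constant $c_0>0$ such that, for any set $P$ of $n$ points in general position in $\cQ$, only $O(n^{3-c_0})$ circles contain four points of $P$ that are not special.
\end{theorem}

Here is the idea. For $a,b\in P$ put $\Theta(a,b)=(x_a-x_b)/(y_a-y_b)$. Four concyclic points satisfy
\begin{equation}\label{eq:theta}
\Theta(a_1,a_2)\Theta(a_3,a_4)=\Theta(a_1,a_3)\Theta(a_2,a_4)=\Theta(a_1,a_4)\Theta(a_2,a_3).
\end{equation}
If there are nearly $n^3$ concyclic quadruples, then any three points of a random one are nearly independent.
We show that this forces the common value in~\eqref{eq:theta} to be close, as measured by heights, to a product of functions of the single points.
The pairs of $P$ can then be sorted into small classes so that $a_1a_2$ and $a_3a_4$ often land in the same class.
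But these two pairs span intersecting lines in $3$-space, and small sets of lines have few intersections unless they lie on quadrics.

The last step uses the complex version~\cite{SZ} of the theorem of Guth and Katz~\cite{GK}.
We treat concurrent lines with approximate groups, as Bays, Dobrowolski, and Zou~\cite{BDZ} do for a related collinearity problem.
The sorting is the hashing by stable distributions of~\cite{DIIM}, and it is preceded by an energy increment in the style of Frieze and Kannan~\cite{FK}.
As far as we are aware, the idea of obtaining upper bounds by passing to a number field and studying the absolute values of $x-x'$ and $y-y'$ belongs to recent work on planar distances~\cite{OAI}; we use no result from that work.

We deal with lines in Section~\ref{sec:secants} and with heights in Section~\ref{sec:heights}. The theorems are proved in Sections~\ref{sec:proof} and~\ref{sec:proof2}.

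\section{Circles and secants}\label{sec:secants}

From now on, $P\subset\cQ$ is a set of $n$ points in general position, and $n$ is sufficiently large. The letter $C$ denotes positive absolute constants that may change from line to line.

Two rich curves meet in at most $8$ points. By inclusion--exclusion there are $O(n^{0.1})$ rich curves, and so $O(n^{0.2})$ points lie on more than one of them.
By general position, a rich curve has bidegree at least $(1,1)$.
We call a pair of points of $P$ \emph{free} if no rich curve contains both.

Identify $\CC\PP^3$ with the non-zero $2\times2$ matrices up to scalars, and $(x,y)\in\cQ$ with the matrix of rank one that has kernel $x$ and image $y$.
Then $\cQ$ is a smooth quadric and its complement is $\mathrm{PGL}_2(\CC)$. Circles are the irreducible plane sections of $\cQ$, and they are also the graphs of M\"obius maps. Any other quadric cuts $\cQ$ in a bicircular quartic.
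Any three points of $P$ lie on exactly one circle.

A \emph{secant} is a line $ab$ through two points of $P$. It meets $\cQ$ only in $a$ and $b$.
If $w\notin\cQ$ lies on $ab$, then the M\"obius map $w$ sends $x_a$ to $y_b$.

We need three known results. The first is the case of three degrees of freedom in the incidence bound of Sheffer, Szab\'o, and Zahl.

\begin{theorem}[\cite{SSZ}]\label{thm:ssz}
Let $\eps>0$ and $k\ge3$. For any $N$ points in $\cQ$, the number of circles containing at least $k$ of them is $O_\eps(N^{3+\eps}/k^5+N/k)$.
\end{theorem}

Applying this to $X\times Y$, where $X,Y\subset\CC\PP^1$ have $m$ elements each and $1\le L\le m/3$, gives
\begin{equation}\label{eq:mobius}
\bigl|\{g\in\mathrm{PGL}_2(\CC): |gX\cap Y|\ge m/L\}\bigr|=O_\eps(L^5m^{1+\eps}).
\end{equation}

\begin{theorem}[\cite{SZ}]\label{thm:sz}
Let $\eps>0$ and $2\le r\le\sqrt N$. Given $N$ lines in $\CC^3$, at most $\sqrt N$ of them in any plane or quadric, the number of points on at least $r$ of the lines is $O_\eps(N^{3/2+\eps}/r^2)$.
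\end{theorem}

The third combines Tao's non-commutative Balog--Szemer\'edi--Gowers theorem with the description by Breuillard, Green, and Tao of approximate subgroups of complex linear groups.

\begin{theorem}[\cite{Tao,BGT}]\label{thm:bgt}
Let $W\subset\mathrm{PGL}_2(\CC)$ be finite and let $L\ge2$. If $g_1g_2^{-1}=g_3g_4^{-1}$ has at least $|W|^3/L$ solutions in $W$, then some coset of a nilpotent subgroup contains at least $L^{-C}|W|$ elements of $W$.
\end{theorem}

A non-trivial nilpotent subgroup centralises some $z\ne1$, and the invertible matrices on the line through $1$ and $z$ have index at most $2$ in the centraliser of $z$. So the coset in Theorem~\ref{thm:bgt} is covered by two lines of $\CC\PP^3$.

\begin{prop}\label{prop:secants}
There is an absolute constant $0<\beta\le1/400$ with the following property.
Let $\cC$ be a set of concyclic quadruples $(a_1,a_2,a_3,a_4)$ of distinct points of $P$, lying on distinct circles, such that no quadruple is special and $\{a_1,a_2\}$ is always free.
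Let $\cL_1,\cL_2,\dotsc$ be sets of secants with $|\cL_j|\le n^{2-2\beta}$ and $\sum_j|\cL_j|\le2n^2$.
If for each quadruple in $\cC$ some $\cL_j$ contains both $a_1a_2$ and $a_3a_4$, then $|\cC|=O(n^{3-\beta/7})$.
\end{prop}

\begin{proof}
Put $R=n^{1-\beta}$. The secants $a_1a_2$ and $a_3a_4$ of a quadruple meet in a point outside $\cQ$, which we call its \emph{vertex}. Any pair of points belongs to at most $n$ quadruples. We discard three kinds of quadruple and then count the rest.

\smallskip\noindent\emph{Step 1: the vertex lies on more than $R$ secants.}
Let $W$ be the set of these vertices, and let $X$ and $Y$ be the sets of $x$- and $y$-coordinates of $P$.
Each $g\in W$ maps a set $X_g\subseteq X$ of more than $R$ elements into $Y$, so $|W|\le n^{1+O(\beta)}$ by~\eqref{eq:mobius}.
Take any $W'\subseteq W$ with $|W'|\ge R$.
By Cauchy--Schwarz, at least $\frac12n^{-2\beta}|W'|^2$ pairs $g,g'\in W'$ satisfy $|X_g\cap X_{g'}|\ge\frac12n^{1-2\beta}$.
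For these pairs, $g'g^{-1}$ maps that many elements of $Y$ into $Y$, so it takes at most $n^{1+O(\beta)}$ values.
By Cauchy--Schwarz again, Theorem~\ref{thm:bgt} applies to $W'$ with $L=n^{O(\beta)}$, and some line contains $n^{1-O(\beta)}$ elements of $W'$.
Repeating this, we cover all but $R$ elements of $W$ by $n^{O(\beta)}$ lines not contained in $\cQ$.

The uncovered vertices belong to at most $Rn^2$ quadruples.
Let $\ell$ be one of the lines. It contains at most two points of $P$.
If $a_1\notin\ell$ and the secant $a_1a_2$ meets $\ell$, then $a_2$ lies in the plane spanned by $a_1$ and $\ell$, and this plane has fewer than $n^{0.9}$ points of $P$ because the pair is free.
So $O(n^{2.9})$ quadruples have their vertex on $\ell$.
If $\beta$ is small enough, this step discards $O(n^{3-\beta})$ quadruples.

\smallskip\noindent\emph{Step 2: $a_3$ and $a_4$ lie on a rich circle $\Gamma$.}
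Let $m=|P\cap\Gamma|$ and $L=n^{\beta/7}$.
By~\eqref{eq:mobius}, only $O_\eps(L^5m^{1+\eps})$ vertices lie on $m/L$ or more secants of $P\cap\Gamma$, and after Step~1 each of them belongs to at most $Rm$ of the quadruples in question.
The other vertices account for at most $n^2m/L$ quadruples, since $a_1a_2$ meets the plane of $\Gamma$ in a single point.
Summing over $\Gamma$, we discard $O_\eps(L^5Rn^{2+\eps}+n^3/L)=O(n^{3-\beta/7})$ quadruples.

\smallskip\noindent\emph{Step 3: two of the points lie on a circle that is not rich but has at least $n^{0.4}$ points.}
By Theorem~\ref{thm:ssz} and a dyadic sum, such circles contain $O_\eps(n^{1.8+\eps}+n^{1.9})$ pairs in all. So we discard $O(n^{2.9})$ quadruples.

\smallskip\noindent\emph{Step 4: the remaining quadruples.}
Keep only the secants that still occur as $a_1a_2$ or $a_3a_4$. Any plane contains at most $n^{0.8}$ of them.
By merging sets, we may assume that there are $O(n^2/R^2)$ sets $\cL_j$, each of size at most $2R^2$. Let $\cL$ be one of them.

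As long as some irreducible quadric $\Sigma$ contains more than $R$ lines of $\cL$, remove those lines from $\cL$. This happens at most $2R$ times. We count the quadruples lost in one round.
If $\Sigma$ is a cone, its apex is not a vertex, by Step~1. So each vertex lies on at most two lines of $\Sigma$, and at most $4|\cL|$ quadruples have exactly one of their two secants in $\Sigma$.
If both secants lie in $\Sigma$, then $\Sigma$ is smooth and the four points lie on the bicircular quartic $\Sigma\cap\cQ$.
As they are not special, one of them lies on a component that is not rich. At most $8n^{0.9}$ lines of $\Sigma$ pass through points of $P$ on such components, so we lose at most $8n^{0.9}$ quadruples of this type for each line removed.
All the rounds together lose $O(R^3)$ quadruples.

Now no plane or quadric contains more than $R$ lines of $\cL$. Add generic lines until there are $\lceil2R^2\rceil$, and choose a generic plane at infinity.
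Each vertex lies on at most $R$ lines, so Theorem~\ref{thm:sz} and a dyadic sum bound the number of quadruples left by $O_\eps(R^{3+\eps})$.
The sum over all $\cL$ is $O_\eps(n^2R^{1+\eps})=O(n^{3-\beta/2})$.
\end{proof}

\section{Heights and frames}\label{sec:heights}

In this section the points of $P$ have algebraic coordinates.
We write $h$ for the absolute logarithmic Weil height of an algebraic number or a projective point; see~\cite{BG}.
We use freely the fact that a bounded number of arithmetic operations and extractions of roots of polynomials of bounded degree, applied to numbers of height at most $t$, yields numbers of height $O(1+t)$.
We also need the uniform bound of Bombieri and Zannier for points of small height.

\begin{theorem}[\cite{BZ}; see also {\cite[Section~4.2]{BG}}]\label{thm:bz}
For all $N$ and $D$ there are $\eps_0>0$ and $q$ such that the following holds.
Let $V\subseteq(\overline\QQ^{\,*})^N$ be defined by polynomials of degree at most $D$.
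Then at most $q$ points of $V$ have height at most $\eps_0$ and lie on no positive-dimensional coset of a subtorus contained in $V$.
\end{theorem}

Represent $z\in\CC\PP^1$ by the vector $(z,1)$, or by $(1,0)$ if $z=\infty$, and write $[z,z']$ for the determinant of two such vectors. For distinct $a,b\in P$ put
\[ \Theta(a,b)=[x_a,x_b]/[y_a,y_b]. \]
This is finite, non-zero, and symmetric.
M\"obius changes of the two coordinates multiply it by a factor of the form $s(a)s(b)$.
On the circle $y=x$ it equals $1$, which proves~\eqref{eq:theta}.

\begin{definition}
A \emph{frame} $F$ is an ordered triple of distinct points of $P$. It determines coordinates in which these points are $(0,0)$, $(1,1)$, $(\infty,\infty)$.
If $a$ has coordinates $(x,y)$ in this frame, put $h_F(a)=1+h(x)+h(y)$.
Let $r_F$ be the least $t$ such that at least $n^{0.9}$ points of $P$ have $h_F\le t$.
The \emph{size} of a pair is
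\[ \size(a,b)=\min_F\max\{r_F,h_F(a),h_F(b)\}. \]
\end{definition}

The first lemma says that, on a large grid of free pairs, $\Theta$ cannot be much simpler than the points themselves.

\begin{lemma}\label{lem:box}
Let $A,B\subset P$ be disjoint, with $|A|=4$ and $|B|\ge n^{0.91}$, and let every pair in $A\times B$ be free. Suppose that
\[ h\left(\frac{\Theta(a,b)\Theta(a',b')}{\Theta(a,b')\Theta(a',b)}\right)\le t\qquad\text{for all $a,a'\in A$ and $b,b'\in B$.} \]
Then some pair in $A\times B$ has size at most $Ct$.
\end{lemma}

\begin{proof}
Write $A=\{a_1,\dots,a_4\}$ and $a_i=(x_i,y_i)$, and work in the frame $F=(a_1,a_2,a_3)$.
Say that a number or projective point is \emph{small} if its height is $O(1+t)$.
Put $\Theta_i(b)=\Theta(a_i,b)$. For $b=(x,y)$ we have
\begin{equation}\label{eq:plane}
[\Theta_1(b):\Theta_2(b):\Theta_3(b)]=[u:v:1],\qquad u=\frac xy,\quad v=\frac{x-1}{y-1}.
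\end{equation}
Off the circle $x=y$ we can recover $b$ from
\begin{equation}\label{eq:inverse}
\frac{u-1}{v-1}=\frac{y-1}{y},\qquad x=uy.
\end{equation}
That circle passes through $a_1$, so by freeness it has fewer than $n^{0.9}$ points of $B$. Delete them.
Fix $b_0\in B$, and put $\alpha_i=\Theta_i(b_0)$ and $\kappa_i(b)=\Theta_i(b)/\alpha_i$. All the ratios $\kappa_i(b)/\kappa_j(b)$ have height at most $t$.

We claim that $t$ is bounded below by a positive absolute constant, and that $[\alpha_1:\alpha_2:\alpha_3]$ is small.
Granting this, \eqref{eq:plane} and~\eqref{eq:inverse} give $h_F(b)\le Ct$ for all $b\in B$. Then $r_F\le Ct$ and $\size(a_1,b_0)\le Ct$, as required.

\smallskip\noindent\emph{Case 1: some circle $\Gamma$ contains at least $n^{0.9}$ points of $B$.}
By freeness, $\Gamma$ misses $A$.
The map~\eqref{eq:plane} is given by forms of bidegree $(1,2)$ whose only common zeros are $a_1,a_2,a_3$, so it takes $\Gamma$ birationally onto an irreducible plane cubic.
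By~\eqref{eq:inverse}, projection from $[1:1:1]$ has degree $1$ on this cubic, so $[1:1:1]$ is its unique singular point.
Hence the distinct points $[\kappa_1(b):\kappa_2(b):\kappa_3(b)]$, $b\in B\cap\Gamma$, lie on an irreducible cubic with singular point $[\alpha_1^{-1}:\alpha_2^{-1}:\alpha_3^{-1}]$.
Ten of them determine the cubic, so its coefficient vector is small, and therefore so is its singular point.
Since it is singular at a point of the torus, the cubic is not a coset of a subtorus, and Theorem~\ref{thm:bz} bounds $t$ from below.

\smallskip\noindent\emph{Case 2: there is no such circle.}
Then a bicircular quartic containing $A$ has fewer than $4n^{0.9}$ points of $B$.
Otherwise one of its components would contain $n^{0.9}$ of them. That component would miss $A$ and have bidegree $(2,2)$, $(2,1)$, or $(1,2)$, and the rest of the curve could contain at most one point of $A$.

For $\{i,j,k,l\}=\{1,2,3,4\}$ consider the form $G_{ij}=[x_i,x][x_j,x][y_k,y][y_l,y]$. It has bidegree $(2,2)$, vanishes on $A$, and equals $\Theta_i\Theta_j$ up to a factor common to all six forms.
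The $4\times4$ matrix whose $i$th row consists of the vector of $x_i$ followed by $\Theta_i$ times the vector of $y_i$ is singular, because $[x_i,x]=\Theta_i[y_i,y]$. Its Laplace expansion gives
\begin{equation}\label{eq:six}
\sum_{i<j}e_{ij}\kappa_i\kappa_j=0,\qquad e_{ij}=\pm\alpha_i\alpha_j[y_i,y_j][x_k,x_l]\ne0.
\end{equation}
This is, up to scaling, the only linear relation among the $G_{ij}$. Indeed, at the point $(x_k,y_i)$ exactly two of them, $G_{ij}$ and $G_{il}$, are non-zero, which fixes the ratio of their coefficients.
So any linear equation in the products $\kappa_i\kappa_j$ that is not a multiple of~\eqref{eq:six} defines a bicircular quartic through $A$, and holds for fewer than $4n^{0.9}$ points of $B$.

It follows first that for all but $O(n^{0.9})$ points of $B$, no proper non-empty subsum of~\eqref{eq:six} vanishes.
Regard~\eqref{eq:six} as a hyperplane in the torus with homogeneous coordinates $\kappa_i\kappa_j$. A point on a positive-dimensional coset in this hyperplane has a vanishing subsum, as one sees by grouping the terms according to their exponents on a one-parameter subgroup. Distinct $b$ give distinct points, so Theorem~\ref{thm:bz} bounds $t$ from below.

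It follows secondly that the vectors $(\kappa_i(b)\kappa_j(b))_{i<j}$, $b\in B$, span the hyperplane, so $[e_{ij}]$ is small by Cramer's rule. Now
\[ [e_{12}e_{34}:e_{13}e_{24}:e_{14}e_{23}]=[1:\pm(x_4-1)(y_4-1):\pm x_4y_4]. \]
Thus $x_4+y_4$ and $x_4y_4$ are small, and so are $x_4$ and $y_4$. The formula for $e_{ik}/e_{jk}$ now shows that each $\alpha_i/\alpha_j$ is small.
\end{proof}

The heights that occur in $P$ may vary enormously. The second lemma finds many quadruples that live at a single scale.

\begin{lemma}\label{lem:scale}
Let $1\le K\le n^{0.01}$, and let $\cC$ be a set of at least $n^3/K$ concyclic quadruples of $P$, lying on distinct circles, none of which is contained in a rich curve.
Then there are a frame, a number $H>0$, and at least $n^3/(CK\log n)^4$ quadruples in $\cC$ such that, in each of them,
all six pairs satisfy $h(\Theta(a,b))\le H$ in the coordinates of this frame, and some free pair has size at least $H/C$.
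\end{lemma}

\begin{proof}
A M\"obius map is determined by its values at three points. So if three points of $P$ have both $h_F\le t$ and $h_{F'}\le t$, then
\begin{equation}\label{eq:change}
h_{F'}(a)\le C\max\{t,h_F(a)\}\qquad\text{for all $a\in P$.}
\end{equation}
For each frame put $B_F=\{a\in P:h_F(a)\le r_F\}$. Go through the frames in order of increasing $r_F$, keeping $F$ if $B_F$ shares at most two points with each set kept so far.
The family $\cF$ of kept frames has $O(n^{0.1})$ members. Define
\[ \sigma(a,b)=\min_{F\in\cF}\max\{h_F(a),h_F(b)\}. \]
By~\eqref{eq:change} and the choice of $\cF$, we have $\sigma(a,b)\le C\size(a,b)$. For a set of points, let $\sigma$ denote the maximum over its pairs.

For each two frames $F,F'\in\cF$, delete three points with the least values of $\max\{h_F,h_{F'}\}$. Delete also the points on two or more rich curves. This removes $O(n^{0.2})$ points and $O(n^{2.2})$ quadruples. Let $P'$ be the set of remaining points.
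For $p\in P'$, let $F_p\in\cF$ minimise $h_F(p)$. Applying~\eqref{eq:change} to $F_p$ and a frame that attains $\sigma(p,a)$ gives
\begin{equation}\label{eq:triangle}
h_{F_p}(a)\le C\sigma(p,a),\qquad\text{and hence}\qquad\sigma(a,b)\le C\max\{\sigma(p,a),\sigma(p,b)\}.
\end{equation}

Next fix $b\in P'$ and $F\in\cF$, and consider the quadruples $\tau\cup\{b\}$ in which the triple $\tau$ has a point $p$ with $F_p=F$.
In the frame $F$, the equation of the circle through $\tau$ has height $O(\sigma(\tau))$.
Discard one such quadruple with the least $\sigma(\tau)$. For each of the others, $b$ is a common point of two distinct circles of height $O(\sigma(\tau))$, so $h_F(b)=O(\sigma(\tau))$.
Thus, after discarding $O(n^{1.1})$ quadruples, every triple $\tau$ in a remaining quadruple $q$ satisfies $\sigma(q)\le C\sigma(\tau)$. At least $n^3/(2K)$ quadruples remain.

Let $D\ge2$ exceed the constants so far, and say that $q$ has \emph{level} $j$ if $D^j\le\sigma(q)<D^{j+1}$.
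Put $U(a,j)=\{a\}\cup\{b\in P':\sigma(a,b)<D^j\}$, and call $a$ \emph{$j$-light} if $|U(a,j+2)|\ge2|U(a,j-2)|$.
A point is $j$-light for at most $4\log_2n$ values of $j$.
Every triple in a quadruple of level $j$ contains a pair with $D^{j-1}\le\sigma(a,b)<D^{j+1}$.
By~\eqref{eq:triangle}, the sets $U(a,j-2)$ and $U(b,j-2)$ are disjoint and both lie in $U(a,j+2)\cap U(b,j+2)$, so $a$ or $b$ is $j$-light.
Hence the quadruple has at least two $j$-light points.
If there are $q_j$ quadruples of level $j$ and $\ell_j$ points that are $j$-light, then $q_j\le\ell_j^2n$, and
\[ \frac{n^3}{2K}\le\sum_jq_j\le\bigl(n\max_jq_j\bigr)^{1/2}\sum_j\ell_j\le\bigl(n\max_jq_j\bigr)^{1/2}\,4n\log_2n. \]
So there is a level $j$ with $q_j\ge n^3/(8K\log_2n)^2$. Keep only this level.

Repeatedly delete any point lying in fewer than $q_j/(2n)$ quadruples, together with those quadruples, and let $p$ be a point that survives.
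At least $q_j/(2n^2)$ other points share a quadruple with $p$, and at least $q_j^2/(16n^3)$ quadruples contain one of them. These are the quadruples we want.
By~\eqref{eq:triangle}, all their points have $h_{F_p}=O(D^j)$. So we take the frame $F_p$, and let $H$ be a suitable constant multiple of $D^j$.

Finally, each of these quadruples has a pair with $\sigma(a,b)\ge D^j$. If this pair is not free, it lies on a rich curve, which misses some point $a'$ of the quadruple. Neither $a$ nor $b$ lies on another rich curve, so $\{a,a'\}$ and $\{b,a'\}$ are free. By~\eqref{eq:triangle}, one of them has $\sigma\ge D^{j-1}$. In either case a free pair has size at least $H/C$.
\end{proof}

\section{Proof of Theorem~\ref{thm:structure}}\label{sec:proof}

We begin with two probabilistic lemmas.
In both, $K\ge2$ and $\cC\subseteq P^4$ is a set of at least $n^3/K$ quadruples, each determined by any three of its entries, and $(a_1,a_2,a_3,a_4)$ is a uniformly random member of $\cC$.
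A \emph{colouring} is a function on $\cC$.

\begin{lemma}\label{lem:sample}
Let $\chi$ be a colouring with $N$ colours, let $i,j,k$ be distinct, and let $0<\eta\le1$.
Let $\xi=\xi(a_i,a_j,\chi)$ and $\zeta=\zeta(a_i,a_k,\chi)$ take values in the unit ball of a real Hilbert space, and suppose that $\EE\langle\xi,\zeta\rangle\ge\eta$.
Then $\chi$ has a refinement $\chi'$ with at most $6KN^2/\eta$ colours such that
\[ \EE\bigl\|\EE(\xi\mid a_i,\chi')\bigr\|^2\ge\eta^3/32. \]
\end{lemma}

\begin{proof}
Call a quadruple good if $\langle\xi,\zeta\rangle\ge\eta/2$. The proportion of good quadruples is at least $\eta/2$.
There are at most $n^2N$ values of $(a_i,a_j,\chi)$. So with probability at least $\eta/4$, this value is shared by at least $\eta n/(4KN)$ good quadruples, and these have distinct entries $a_k$.
A random sample of $\lceil4KN/\eta\rceil$ points of $P$ contains one of those entries with probability at least $1/2$.
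Hence there is a fixed sample such that, with probability at least $\eta/8$, some point $p$ in it satisfies
\[ \langle\xi(a_i,a_j,\chi),\zeta(a_i,p,\chi)\rangle\ge\eta/2. \]
Let $\chi'$ record $\chi$ together with the first such $p$, or the fact that there is none.
Whenever $p$ exists, $\EE(\xi\mid a_i,\chi')$ has inner product at least $\eta/2$ with $\zeta(a_i,p,\chi)$, and so has norm at least $\eta/2$.
\end{proof}

Let $\Omega$ be a second probability space. For a real random variable $Y$ on $\Omega$, write $\|Y\|_0$ for the expectation of $\min\{1,|Y|\}$. This satisfies the triangle inequality.
Let $Z$ denote a standard Cauchy random variable.

\begin{lemma}\label{lem:calibrate}
Suppose that to each pair occurring in a quadruple of $\cC$ there is attached a random variable $X(a,b)=X(b,a)$ on $\Omega$, distributed as $sZ$ for some $s=s(a,b)\in[0,1]$, and that all quadruples satisfy
\[ X(a_1,a_2)+X(a_3,a_4)=X(a_1,a_3)+X(a_2,a_4)=X(a_1,a_4)+X(a_2,a_3). \]
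Then for each $\delta>0$ there are random variables $g_i(a)$ on $\Omega$, for $1\le i\le4$ and $a\in P$, such that
\begin{equation}\label{eq:close}
\Bigl\|X(a_1,a_2)+X(a_3,a_4)-\sum_{i=1}^4g_i(a_i)\Bigr\|_0\le\delta
\end{equation}
for at least $n^3/K^{C(\delta)}$ quadruples in $\cC$, where $C(\delta)$ depends only on $\delta$.
\end{lemma}

\begin{proof}
Let $\eta>0$ be small in terms of $\delta$. Put $\Phi(t)=\sqrt{1+t^2}$ and $f=\Phi'$. Then $f$ is odd, $|f|\le1$, and $f'(t)=(1+t^2)^{-3/2}\le1$.
We construct in stages a colouring $\chi$ and bounded random variables $g_i(a,\chi)$ on $\Omega$, starting with one colour and $g_i=0$.
On the probability space $\cC\times\Omega$, write
\[ X_{ij}=X(a_i,a_j),\qquad Y_{ij}=X_{ij}-g_i(a_i,\chi)-g_j(a_j,\chi),\qquad f_{ij}=f(Y_{ij}). \]
The sums $Y_{12}+Y_{34}$, $Y_{13}+Y_{24}$, $Y_{14}+Y_{23}$ have a common value $S$.
Since $f$ is odd and increasing, each of
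\[ T_1=f_{12}+f_{34},\qquad T_2=f_{13}+f_{24},\qquad T_3=f_{14}+f_{23} \]
has the same sign as $S$. Expanding the products gives
\[ \Delta:=\EE(T_1T_2+T_1T_3+T_2T_3)=\sum_{i=1}^4\ \sum_{\substack{j<k\\ j,k\ne i}}\EE f_{ij}f_{ik}. \]

Suppose that $\Delta>\eta$, and choose $i$ for which the inner sum exceeds $\eta/4$.
Regard $f_{ij}$ as a function of $(a_i,a_j,\chi)$ with values in the unit ball of $L^2(\Omega)$, and put $\mu_j=\EE(f_{ij}\mid a_i,\chi)$, the average being over $\cC$ only.
If
\[ \EE\langle f_{ij}-\mu_j,f_{ik}-\mu_k\rangle>\eta/24 \]
for some $j\ne k$, apply Lemma~\ref{lem:sample} to half of each of these two vectors. The resulting refinement increases $\sum_j\EE\|\mu_j\|^2$ by at least $\eta^3/C$.
This sum is at most $3$, so after $O(\eta^{-3})$ refinements all three of these covariances are at most $\eta/24$. Then $u=\sum_{j\ne i}\mu_j$ satisfies $|u|\le3$ and
\[ \EE\|u\|^2\ge2\sum_{j<k}\EE\langle\mu_j,\mu_k\rangle\ge2\left(\frac\eta4-\frac{3\eta}{24}\right)=\frac\eta4. \]
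Complete the stage by adding $u/3$ to $g_i$. As $\Phi(t-s)\le\Phi(t)-sf(t)+s^2/2$, the potential
\[ \Psi=\sum_{j<k}\EE\bigl(\Phi(Y_{jk})-\Phi(X_{jk})\bigr), \]
summed over all six pairs, decreases by at least $\EE\|u\|^2/6\ge\eta/24$.

After $r$ stages we have $|Y_{jk}-X_{jk}|\le r$, so $\Phi(Y_{jk})-\Phi(X_{jk})\ge-\min\{r,|X_{jk}|\}$. Also $\EE\min\{r,|Z|\}=O(\log(2+r))$.
Therefore $r\eta=O(\log(2+r))$, and we reach $\Delta\le\eta$ within $\eta^{-2}$ stages. The number of colours is then at most $K^{O_\eta(1)}$.

At this point $\Psi\le0$. So the positive parts of the differences $\Phi(Y_{jk})-\Phi(X_{jk})$, like the negative parts, have expectation $O(\log(1/\eta))$.
Put $\Lambda=\log^2(1/\eta)$. By Markov's inequality and the Cauchy tail bound, the event $E$ that all six $|Y_{jk}|\le\Lambda$ has probability $1-O(1/\log(1/\eta))$.
On $E$, the mean value theorem gives $|T_1|,|T_2|\ge|S|(1+\Lambda^2)^{-3/2}$. The three products in $\Delta$ are non-negative, so
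\[ \EE(S^2\mathbf{1}_E)\le\eta(1+\Lambda^2)^3. \]
If $\eta$ is small enough, it follows that $\EE\min\{1,|S|\}\le\delta/2$.
Then at least half of the quadruples have $\|S\|_0\le\delta$, and we fix the colour that is most frequent among them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
We first reduce to algebraic points. Choose coordinates in which all points are finite, and for $0\le i,j\le2$ form the matrix of values on $P$ of the monomials of bidegree at most $(i,j)$.
By the Nullstellensatz, the $\QQ$-algebra generated by the coordinates and the inverses of the non-zero minors of these matrices has a homomorphism to $\overline\QQ$.
Applying it does not change which subsets lie on a curve of bidegree $(i,j)$.
A large subset of such a curve lies on an irreducible one exactly when no curve of smaller bidegree contains more than $8$ of its points. So general position, concyclicity, and specialness are all preserved, and we may assume that $P$ is defined over a number field $k$.

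Take $\beta$ from Proposition~\ref{prop:secants}. We shall choose small absolute constants $\delta_0$, then $\delta=\beta\delta_0$, and then $c_0$.
Suppose that at least $n^{3-c_0}$ circles contain a quadruple that is not special, and pick one such quadruple on each.
Apply Lemma~\ref{lem:scale}, and use the coordinates of the frame it gives.
We obtain $H>0$ and a set $\cC$ of at least $n^{3-5c_0}$ ordered quadruples, in which all pairs have $h(\Theta)\le H$, and $\{a_1,a_2\}$ is free and has size at least $H/C$.

For each place $v$ of $k$, let $|\cdot|_v$ extend the usual absolute value on $\QQ_v$, put $n_v=[k_v:\QQ_v]/[k:\QQ]$, and let $Z_v$ be an independent copy of $Z$. For $z\in k^*$ we have $2h(z)=\sum_vn_v\bigl|\log|z|_v\bigr|$. Define
\[ \lambda(z)=\frac1{2H}\sum_vn_vZ_v\log|z|_v. \]
Then $\lambda(zz')=\lambda(z)+\lambda(z')$, and by the stability of the Cauchy law, $\lambda(z)$ is distributed as $(h(z)/H)Z$. Since $|Z|\ge1$ with probability $1/2$,
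\begin{equation}\label{eq:cauchy}
\|\lambda(z)\|_0\ge\tfrac12\min\{1,h(z)/H\}.
\end{equation}
By~\eqref{eq:theta}, Lemma~\ref{lem:calibrate} applies to $X(a,b)=\lambda(\Theta(a,b))$ with $K=n^{5c_0}$. If $c_0$ is small enough in terms of $\delta$, at least $n^{3-\beta/20}$ quadruples satisfy~\eqref{eq:close}. Keep only these.
Call $(a_1,a_2)$ the \emph{first pair} and $(a_3,a_4)$ the \emph{second pair} of a quadruple. To a first pair $(a,b)$ attach the random variable $Y(a,b)$, and to a second pair the variable $Y'(a,b)$, where
\[ Y(a,b)=X(a,b)-g_1(a)-g_2(b),\qquad Y'(a,b)=g_3(a)+g_4(b)-X(a,b). \]
Thus $\|Y(a_1,a_2)-Y'(a_3,a_4)\|_0\le\delta$ for every quadruple.

We claim that for any random variable $Y_0$, fewer than $n^{1.98}$ first pairs satisfy $\|Y(a,b)-Y_0\|_0\le\delta_0$.
Otherwise, by convexity, these pairs would include a grid $A\times B$ with $|A|=4$ and $|B|\ge n^{0.92}/C\ge n^{0.91}$. On this grid,
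\[ \lambda\left(\frac{\Theta(a,b)\Theta(a',b')}{\Theta(a,b')\Theta(a',b)}\right)=Y(a,b)+Y(a',b')-Y(a,b')-Y(a',b), \]
and the right-hand side has $\|\cdot\|_0\le4\delta_0$.
By~\eqref{eq:cauchy}, Lemma~\ref{lem:box} applies with $t=8\delta_0H$, and gives a first pair of size at most $C\delta_0H$. This is impossible if $\delta_0$ is small enough, which proves the claim.

Now let $r=\lceil(\log n)/(50\delta_0)\rceil$. Choose independently $\omega_1,\dots,\omega_r$ from $\Omega$ and $\theta_1,\dots,\theta_r$ uniformly from $[0,1]$.
Give each first or second pair, with attached variable $V$, the \emph{label}
\[ \bigl(\lfloor V(\omega_1)+\theta_1\rfloor,\dots,\lfloor V(\omega_r)+\theta_r\rfloor\bigr). \]
Pairs with variables $V$ and $V'$ get the same label with probability $(1-\|V-V'\|_0)^r$.
For the two pairs of a quadruple this is at least $(1-\delta)^r\ge n^{-\beta/20}$.
On the other hand, by the claim, the expected number of first pairs with the same label as a given first pair is at most $n^{1.98}+n^2(1-\delta_0)^r\le2n^{1.98}$. So this number exceeds $n^{1.99}$ with probability at most $2n^{-0.01}$.
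We can therefore fix the labels so that, in at least $\frac12n^{3-\beta/10}$ quadruples, the two pairs have the same label, and at most $n^{1.99}$ first pairs carry that label.

From these quadruples, discard those whose second pair occurs in fewer than $n^{1-\beta}$ of them. We lose at most $n^{3-\beta}$.
Each label occurred in at most $n^{2.99}$ quadruples, so it is now carried by at most $n^{1.99+\beta}$ second pairs.
For each label, form the set of secants spanned by its remaining first and second pairs.
Each of these sets has size at most $n^{1.99}+n^{1.99+\beta}\le n^{2-2\beta}$, and their total size is at most $2n^2$.
By Proposition~\ref{prop:secants}, only $O(n^{3-\beta/7})$ quadruples remain. This is a contradiction, as there are at least $\frac14n^{3-\beta/10}$.
\end{proof}

\section{Proof of Theorems~\ref{thm:bound}, \ref{thm:ordinary}, and~\ref{thm:conics}}\label{sec:proof2}

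We may assume that $c_0\le1/2$, and we put $c=c_0/4$.
Let $\Gamma_1,\Gamma_2,\dotsc$ be the rich curves, and let $m_i$ be the number of points of $P$ that lie on $\Gamma_i$ and on no other rich curve. Order the curves so that $m_1\ge m_2\ge\dotsb$.

\begin{lemma}\label{lem:triples}
The number of triples of $P$ whose circle is not ordinary is at most
\[ \frac16\sum_im_i^3+\sum_{i<j}m_im_j^2+O(n^{3-c}), \]
where the first sum is over rich curves of bidegree $(1,1)$ or $(2,2)$, and the second is over pairs of rich circles.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:ssz}, the circles that are not rich but have more than $n^c$ points contain $O_\eps(n^{3-2c+\eps}+n^{2.8})=O(n^{3-c})$ triples.
Of the circles with at most $n^c$ points, $O(n^{3-c_0})$ contain a quadruple that is not special or a point on two rich curves, and these also contain $O(n^{3-c})$ triples.

Any other triple that we must count lies on a rich circle, or extends to a special quadruple on a circle that is not rich.
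By B\'ezout's theorem, such a quadruple lies on a rich curve of bidegree $(2,2)$ or has two points on each of two rich circles.
The triples on a single rich curve are covered by the first sum, with an error of $O(n^{2.2})$.
For rich circles $\Gamma_i$ and $\Gamma_j$, there are at most $\frac12m_i\binom{m_j}2$ concyclic quadruples with two points on each, and each quadruple contains four triples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
As $\sum_im_i\le n$, the bound in Lemma~\ref{lem:triples} is $O(nM^2+n^2m+n^{3-c})$. Distinct circles contain distinct triples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordinary}]
Put $\delta'=\delta+n^{-c}$, which we may assume to be small, and $s=\sum_im_i$.
The bound in Lemma~\ref{lem:triples} is $O(n^2m_1+n^{3-c})$, so $m_1=\Omega(n)$.
Comparing it with the expansion of $s^3/6$ gives
\[ \frac{n^3-s^3}6+\frac12\sum_{i<j}m_im_j(m_i-m_j)+\sum_{i<j<k}m_im_jm_k=O(\delta'n^3), \]
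where the sums are now over all rich curves and every term is non-negative. Hence $n-s=O(\delta'n)$.
For $k\ge3$, the terms indexed by $(1,k)$ and $(1,2,k)$ add up to at least $m_1^2m_k/2$, so $\sum_{k\ge3}m_k=O(\delta'n)$.
If $\Gamma_1$ and $\Gamma_2$ are both circles, their union is the required curve.
If not, the term $m_1m_2^2$ is absent from Lemma~\ref{lem:triples}, so we may replace $m_1-m_2$ by $m_1+m_2$ above. Then $m_2=O(\delta'n)$, and any bicircular quartic containing $\Gamma_1$ will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conics}]
There are $O(n^{0.1})$ irreducible plane curves of degree at most $4$ that contain at least $(n-2)^{0.9}$ points of $P$.
Only $O(n^{0.2})$ points are singular on one of them or lie on two of them, and these points lie on $O(n^{4.2})$ of the conics being counted.

Let $z_1,z_2$ be any two other points of $P$. Sending $p$ to the pair of lines $(z_1p,z_2p)$ is a birational map from $\CC\PP^2$ to $\cQ$.
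It takes $P\setminus\{z_1,z_2\}$ to a set in general position, and the irreducible conics through $z_1$ and $z_2$ to circles.
A rich curve for this set comes from one of the plane curves above. If that curve has degree $e$ and multiplicities $\nu_1,\nu_2\le1$ at $z_1,z_2$, then the bidegree is $(e-\nu_1,e-\nu_2)$. So $e\le3$, and the rich curve has at most $M$ points.
A rich circle comes from a conic through $z_1$, so there is at most one.
By Lemma~\ref{lem:triples}, the number of conics through $z_1$, $z_2$, and four further points of $P$ is $O(n^{3-c}+nM^2)$. It remains to sum over $z_1$ and $z_2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDZ} M.~Bays, J.~Dobrowolski, and T.~Zou, \emph{Elekes--Szab\'o for collinearity on cubic surfaces}, arXiv:2212.14059.

\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BZ} E.~Bombieri and U.~Zannier, \emph{Algebraic points on subvarieties of $\mathbb{G}_m^n$}, Internat.\ Math.\ Res.\ Notices (1995), no.~7, 333--347.

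\bibitem{BGT} E.~Breuillard, B.~Green, and T.~Tao, \emph{Approximate subgroups of linear groups}, Geom.\ Funct.\ Anal.\ \textbf{21} (2011), 774--819.

\bibitem{DIIM} M.~Datar, N.~Immorlica, P.~Indyk, and V.~S.~Mirrokni, \emph{Locality-sensitive hashing scheme based on $p$-stable distributions}, Proc.\ 20th Symposium on Computational Geometry, 2004, 253--262.

\bibitem{ES} G.~Elekes and E.~Szab\'o, \emph{On triple lines and cubic curves: the orchard problem revisited}, arXiv:1302.5777.

\bibitem{FK} A.~Frieze and R.~Kannan, \emph{Quick approximation to matrices and applications}, Combinatorica \textbf{19} (1999), 175--220.

\bibitem{GT} B.~Green and T.~Tao, \emph{On sets defining few ordinary lines}, Discrete Comput.\ Geom.\ \textbf{50} (2013), 409--468.

\bibitem{GK} L.~Guth and N.~H.~Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann.\ of Math.\ \textbf{181} (2015), 155--190.

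\bibitem{LMMSSZ} A.~Lin, M.~Makhul, H.~N.~Mojarrad, J.~Schicho, K.~Swanepoel, and F.~de~Zeeuw, \emph{On sets defining few ordinary circles}, Discrete Comput.\ Geom.\ \textbf{59} (2018), 59--87.

\bibitem{LS19} A.~Lin and K.~Swanepoel, \emph{Ordinary planes, coplanar quadruples, and space quartics}, J.\ London Math.\ Soc.\ \textbf{100} (2019), 937--956.

\bibitem{LS} A.~Lin and K.~Swanepoel, \emph{Ordinary hyperspheres and spherical curves}, arXiv:1905.09639.

\bibitem{OAI} OpenAI, \emph{The weak pinned planar distance theorem} and \emph{A power saving for planar unit distances}, preprints, September 2026, \texttt{github.com/openai/math}.

\bibitem{RSZ} O.~E.~Raz, M.~Sharir, and F.~de~Zeeuw, \emph{The Elekes--Szab\'o theorem in four dimensions}, Israel J.\ Math.\ \textbf{227} (2018), 663--690.

\bibitem{SSZ} A.~Sheffer, E.~Szab\'o, and J.~Zahl, \emph{Point-curve incidences in the complex plane}, Combinatorica \textbf{38} (2018), 487--499.

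\bibitem{SZ} A.~Sheffer and J.~Zahl, \emph{Distinct distances in the complex plane}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{374} (2021), 6691--6725.

\bibitem{Tao} T.~Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica \textbf{28} (2008), 547--594.

\end{thebibliography}

\end{document}
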